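# Preconditioned Polynomials and Unseen Eigenvalues

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many samples are needed to estimate spectral properties of the second-moment matrix $\Sigma=\mathbb E[xx^*]$ of an *arbitrary* distribution on unit vectors in dimension $d$. If the vectors come from a known orthonormal basis, this is the classical problem of estimating the unseen, and about $d/\log d$ samples suffice. We show that the same number suffices for every distribution.

We determine the sample complexity of the von Neumann entropy of $\Sigma$ to be $\Theta\big(\frac{d}{\epsilon\log d}+\frac{\log^2 d}{\epsilon^2}\big)$. For errors $\epsilon\ge d^{-c}$, we also give optimal estimators for the rank, for the sorted spectrum, and for the trace distance between two such matrices. As an application, the number of connected components of any graph can be estimated from a vanishing fraction of its edges.

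All of our estimators use half of the sample to choose a congruence, and the other half to estimate the trace of a low-degree polynomial in the transformed matrix.

## 1 Introduction

Suppose that each image in a large collection is embedded as a unit vector $x\in\mathbb R^d$, and that we can inspect only a random sample. The eigenvalues of $\Sigma=\mathbb E[xx^*]$ form a probability vector that describes how diverse the collection is. The exponential of their entropy is the *Vendi score* [FD23], which is used to evaluate generative models. The usual estimate computes the score from the empirical matrix. With $n\ll d$ samples, that matrix has rank at most $n$, and most of the spectrum may be invisible in it.

One special case is well understood. If $x$ is always a standard basis vector, then $\Sigma$ is diagonal and we are sampling from a distribution on $d$ symbols. Valiant and Valiant [VV11] showed that $\Theta(d/\log d)$ samples are then necessary and sufficient for the entropy, the support size, and the distance between two distributions. The estimators for this case count repeated symbols. General vectors may never repeat, and the eigenbasis of $\Sigma$ cannot be learned from so few of them.

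Kong and Valiant [KV17] showed that sublinear spectrum estimation is also possible when $x$ is a linear image of independent coordinates with bounded fourth moments. That assumption excludes the diagonal case, as well as distributions with many small clusters. This leaves open whether $o(d)$ samples suffice when nothing is assumed about the distribution.

We show that they do. In the ranges given in Table 1, not knowing the eigenbasis costs only a constant factor.

| Quantity | Plug-in estimator needs | This paper | Matching lower bound |
|---|---|---|---|
| Entropy | $\Omega(d/\epsilon)$ | $\frac{d}{\epsilon\log d}+\frac{\log^2d}{\epsilon^2}$ | [WY16, JVHW15] |
| Rank | $\Omega(d\log\frac1\epsilon)$ | $\frac{d}{\log d}\log^2\frac1\epsilon$ | [WY19] |
| Sorted spectrum, in $\ell_1$ | $\Omega(d/\epsilon^2)$ | $\frac{d}{\epsilon^2\log d}$ | [HJW18] |
| Trace distance | $\Omega(d/\epsilon^2)$ | $\frac{d}{\epsilon^2\log d}$ | [JHW18] |

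*Table 1: Samples needed for a small error $\epsilon$, up to constant factors. For the rank, the error is $\epsilon d$ and the nonzero eigenvalues are at least $1/d$. The last three rows assume $\epsilon\ge d^{-c}$ for an absolute constant $c>0$. All lower bounds already hold for basis vectors.*

### 1.1 Our Results and Techniques

Traces of polynomials in $\Sigma$ have unbiased estimators, but the variance limits the degree to $O(\log n)$. Such a polynomial cannot resolve eigenvalues near $1/d$ while also covering eigenvalues near $1$. In the diagonal case one first sorts the symbols into frequent and rare ones. The matrix analogue would be to cut $\Sigma$ along the eigenspaces of the empirical matrix, but this discards the off-diagonal blocks.

We instead replace $\Sigma$ by $R^*\Sigma R$, where $R$ is computed from a pilot sample. The result has bounded norm, and polynomials in it can be estimated accurately (Section 3). A congruence does not preserve eigenvalues. It does preserve three things, and each gives an estimator.

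* It changes the *determinant* by a known factor. Writing the entropy as an integral of log-determinants gives Theorem 4.1.
* It preserves the *rank*, which gives Theorem 5.2.
* It preserves the *number of positive eigenvalues*. Using a different congruence for each threshold, we recover the spectrum of a difference $\Sigma_P-\Sigma_Q$ (Theorem 6.1). For small thresholds the pilot is too coarse, and the congruence is itself a polynomial in the unknown matrices.

### 1.2 Related Work

Localizing with one sample and estimating an approximating polynomial with another is a standard method for nonsmooth functionals [LNS99, CL11]. It gave the optimal rates for discrete distributions [WY16, JVHW15, WY19, JHW18, HJW18]. We follow this outline, and our polynomial for the rank is the one in [WY19].

Cyclic products of samples were used to estimate spectral moments in [LNW14, KV17]. Products over independent blocks are used for bias reduction in [KL23]. For arbitrary unit vectors, Bach [Bac23] and Ospanov and Farnia [OF25] analyze the plug-in entropy, which cannot work with $o(d)$ samples [Pan03]. To our knowledge, no estimator using $o(d)$ samples was known in this generality for any row of Table 1.

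Several ingredients come from numerical linear algebra, where the whole matrix is available. These are approximating a matrix by a uniform sample [CLM+15], computing log-determinants by Chebyshev expansion and preconditioning [HMS15, WPH+22], and counting eigenvalues by combining Sylvester's law of inertia with absolute-value preconditioning [VY17].

Recent work estimates the spectrum, entropy and trace distance of quantum states [PSTW26, BST26, CGW26a, CGW26b]. There the samples must be measured, and nearly $d^2$ copies are necessary [FOW26]. In our model the vectors are observed exactly.

## 2 Preliminaries

Let $P,Q$ be distributions on the unit ball of $\mathbb C^d$, with second-moment matrices $\Sigma_P,\Sigma_Q$. Real vectors are a special case. Write
$$S=\Sigma_P+\Sigma_Q,\qquad A=\Sigma_P-\Sigma_Q.$$
For one-sample problems we take $Q$ to be the point mass at $0$, so that $S=A=\Sigma$.

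The *error* of an estimator is its root mean squared error. Logarithms are natural, $\|\cdot\|$ is the operator norm, and scalars added to matrices are multiples of the identity. The notation $\lesssim$ and $\asymp$ hides absolute constants.

Our estimators take $2n$ samples from each distribution, which affects only constants. The first $n$ form the *pilot*, with empirical matrices $\hat\Sigma,\hat S,\hat A$. The other $n$ form the *main sample*. We set
$$L=\log n,\qquad \Delta=C_0L/n,\qquad k=\lfloor\gamma L\rfloor,$$
where $C_0$ is a large constant and $\gamma$ a small one, both fixed in Section 3. Throughout, $2\le d\le n^2$. We assume that $n$ exceeds an absolute constant, since our bounds are trivial otherwise.

**Theorem 2.1 (Matrix Bernstein [Tro15]).** *Let $X_i$ be independent centered Hermitian $d\times d$ matrices with $\|X_i\|\le b$ and $\|\sum_i\mathbb EX_i^2\|\le v$. Then $\Pr[\|\sum_iX_i\|\ge u]\le2d\exp\big(-u^2/(2v+2bu/3)\big)$.*

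We need four polynomials. They are built in the usual way from Chebyshev polynomials, and the proofs are in Appendix A.

**Lemma 2.2.** *Let $0<a\le1/4$, and let $k,\ell\ge1$ be integers. There are real polynomials as follows.*

1. *One of degree at most $k$ that is within $2e^{-k\sqrt a}/(k\sqrt a)$ of $\log b$ on $[a,2]$.*
2. *One of degree at most $k$ that vanishes at $0$, lies in $[0,1]$ on $[0,a]$, and is within $2e^{-k\sqrt a}$ of $1$ on $[a,2]$.*
3. *One, $p$, of degree at most $2/\sqrt a$, with $\frac12\le\sqrt b\,p(b)\le1$ on $[a,2]$.*
4. *One, $q_\ell$, of degree at most $11\ell$, with $|q_\ell(b)-\mathbf 1[b>0]|\lesssim(1+\ell|b|)^{-3}e^{-\ell b^2}$ on $[-1,1]$.*

*Moreover, if a polynomial of degree $j$ is $O(1)$ on $[1,2]$ or on $[-1,1]$, then the absolute values of its coefficients sum to at most $C^{j+1}$ for an absolute constant $C$.*

**Lower bounds.** Taking $x=e_i$ with probability $p_i$ embeds discrete distributions in our model. So the following known bounds on the minimax error apply here, for $n\gtrsim d/\log d$.

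* For the entropy it is $\gtrsim d/(n\log d)+\log d/\sqrt n$ [WY16, JVHW15].
* For the support size, when nonzero probabilities are at least $1/d$ and $n\le d\log d$, it is $d\exp(-\Theta(\sqrt{n\log d/d}))$ [WY19].
* For the sorted distribution in $\ell_1$ it is $\gtrsim\sqrt{d/(n\log n)}$ [HJW18]. The same holds for the $\ell_1$ distance when $\log n\lesssim\log d$ [JHW18].

## 3 Preconditioned Polynomials

This section identifies the quantities that the main sample can estimate. Below, "known" means determined by the pilot.

**Definition 3.1 (Preconditioned Polynomial).** For a known matrix $R$, let $\kappa(R)=\|R\|^2\,\|R^*SR\|$. An *$R$-variable* is a matrix
$$Z=Z_0+R^*(u\Sigma_P+v\Sigma_Q)R,$$
where $Z_0$ and $u,v\in[-1,1]$ are known. A *preconditioned polynomial* is a known linear combination of traces $\operatorname{tr}(Z_1\cdots Z_j)$ of $R$-variables such that:

1. $\kappa(R)\le2/\Delta$;
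2. every variable has norm at most $2$;
3. every product has $j\le k$ factors, and the absolute values of the coefficients sum to at most $C_1^k$.

Here $C_1$ is an absolute constant large enough for the polynomials that we build from Lemma 2.2. It does not depend on $\gamma$ or $C_0$.

> **Algorithm 1 (Block Estimator).** Split the main sample into $k$ blocks, each with $m=\lfloor n/k\rfloor$ points from each distribution. In every product $Z_1\cdots Z_j$, replace the $i$th factor by its empirical version $\tilde Z_i$, computed from block $i$. Output the real part of the resulting linear combination of traces.

### 3.1 Pilot Analysis

The pilot sees little of the spectrum below $\Delta$. Above that scale it is accurate in a relative sense.

**Lemma 3.2.** *If $C_0$ is large enough, then with probability at least $1-n^{-10}$, for all $\mu\in[\Delta,2]$,*
$$\pm(\hat S-S),\ \ \pm(\hat A-A)\ \preceq\ \tfrac1{10}\sqrt{\Delta/\mu}\,(S+\mu).\tag{1}$$
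*In particular,*
$$0.9\,(S+\mu)\preceq\hat S+\mu\preceq1.1\,(S+\mu).\tag{2}$$

*Proof.* Fix $\mu$, and for $x\sim P$ let $Y=(\Sigma_P+\mu)^{-1/2}xx^*(\Sigma_P+\mu)^{-1/2}$. Then $0\preceq Y\preceq1/\mu$ and $\mathbb EY^2\preceq1/\mu$. Put $s=\sqrt{\Delta/\mu}/30$. By Theorem 2.1,
$$\pm(\hat\Sigma_P-\Sigma_P)\preceq s(\Sigma_P+\mu),$$
except with probability $2d\,e^{-ns^2\mu/3}=2d\,n^{-C_0/2700}$. Take a union bound over $P$, $Q$ and the values $\mu=2^i\Delta\le2$. Adding the bounds for $P$ and $Q$ loses a factor $2$, and passing to intermediate $\mu$ loses a factor $\sqrt2$. Finally, $2\sqrt2/30<1/10$. ∎

From now on we condition on a pilot satisfying (1). Every output is restricted to the range of the quantity being estimated. The remaining pilots therefore add $O(dn^{-5})$ to the error, which is negligible in all of our bounds.

### 3.2 Variance Analysis

**Lemma 3.3.** *Let $Z_1,\dots,Z_j$ be $R$-variables of norm at most $\beta$, with $j\le k$. Then $\operatorname{tr}(\tilde Z_1\cdots\tilde Z_j)$ has mean $\operatorname{tr}(Z_1\cdots Z_j)$ and variance at most $d\,(\beta^2+2\kappa(R)/m)^j$.*

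*Proof.* The idea is that each sample has rank one, so a trace factors into a cycle of inner products that we can integrate one at a time.

Write $\tilde Z_i=Z_i+E_i^P+E_i^Q$. Each $E$ is an average of $m$ independent centered matrices $yy^*-\mathbb Eyy^*$, times a scalar in $[-1,1]$. Here $y=R^*x$, so $|y|^2\le r:=\|R\|^2$ and $\mathbb Eyy^*\preceq\rho:=\|R^*SR\|$.

Expand the trace by choosing one of the three summands at each position. By independence, the terms containing an $E$ have mean zero and are mutually orthogonal.

Consider a term with $s\ge1$ random factors. Expanding its averages gives $m^s$ orthogonal summands, each with weight $m^{-s}$. Centering in each argument is an orthogonal projection in $L^2$, so dropping it can only increase the second moment. The term therefore has second moment at most
$$m^{-s}\,\mathbb E\prod_{i=1}^s|y_i^*M_iy_{i+1}|^2.$$
Here $y_1,\dots,y_s$ are independent, $y_{s+1}=y_1$, and the $M_i$ are fixed matrices with $\prod_i\|M_i\|\le\beta^{j-s}$.

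Bound the last factor by $r\|M_s\|^2|y_1|^2$. Then integrate $y_s,y_{s-1},\dots,y_2$ in this order, using
$$\mathbb E_{y_{i+1}}|y_i^*M_iy_{i+1}|^2\le\rho r\|M_i\|^2.$$
Finally, $\mathbb E|y_1|^2\le\rho d$. So the second moment is at most $d\,(\rho r/m)^s\beta^{2(j-s)}$. There are $\binom js2^s$ such terms, and summing over $s$ proves the lemma. ∎

**Theorem 3.4.** *If $\gamma$ is small enough, Algorithm 1 estimates every real-valued preconditioned polynomial without bias and with standard deviation at most $n^{1/10}\sqrt d$.*

*Proof.* We have $2\kappa(R)/m\le8k/(C_0L)\le1$. By Lemma 3.3, each trace has variance at most $5^kd$. The total standard deviation is thus at most $(\sqrt5\,C_1)^k\sqrt d$. Choose $\gamma\le1/(10\log(\sqrt5\,C_1))$. ∎

We will integrate such estimates over a real parameter, reusing the same sample. By Minkowski's inequality, the error of the integral is at most the integral of the errors.

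## 4 Entropy from Preconditioned Polynomials

Let $H(\Sigma)=-\operatorname{tr}(\Sigma\log\Sigma)$.

**Theorem 4.1.** *For all $n\ge d/\log d$ there is an estimator that, for every distribution on unit vectors in $\mathbb C^d$, estimates $H(\Sigma)$ with error*
$$O\Big(\frac d{n\log d}+\frac{\log d}{\sqrt n}\Big).$$

*Proof.* We write the entropy in terms of regularized determinants, and treat them according to the size of the regularizer.

For $t\ge0$ we have $-t\log t=\int_0^1\log(1+t/\lambda)\,d\lambda-g(t)$, where $g(t)=(1+t)\log(1+t)$. Hence
$$H(\Sigma)=\int_0^1F(\lambda)\,d\lambda-\operatorname{tr}g(\Sigma),\qquad F(\lambda)=\log\det(I+\Sigma/\lambda).$$
Put $\lambda_0=\Delta/k^2\asymp1/(nL)$ and $\lambda_1=L^4\Delta$.

*The smooth term.* Estimate $\operatorname{tr}g(\Sigma)$ by $\operatorname{tr}g(\hat\Sigma)$. Both matrices have trace one. On positive semidefinite matrices of trace one, the function $\operatorname{tr}g(Z)-\operatorname{tr}Z$ has gradient $\log(I+Z)$, of Frobenius norm at most $1$. Since $\mathbb E\|\hat\Sigma-\Sigma\|_F^2\le1/n$, this term contributes error $O(1/\sqrt n)$.

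*The range $\lambda<\lambda_0$.* Here we use our estimate of $F(\lambda_0)$. As $0\le F(\lambda)-F(\lambda_0)\le d\log(\lambda_0/\lambda)$, the substitution costs at most $d\lambda_0$ after integration.

*The range $\lambda_0\le\lambda\le\lambda_1$.* Let
$$M=\hat\Sigma+\Delta+\lambda,\qquad R=M^{-1/2},\qquad B=R(\Sigma+\lambda)R.$$
Then $F(\lambda)=\log\det(M/\lambda)+\operatorname{tr}\log B$, and the first summand is known. By (2),
$$0.9\,(\Sigma+\lambda)\preceq M\preceq1.1\,(1+\Delta/\lambda)(\Sigma+\lambda).$$
So $B$ has its spectrum in $[a,2]$, where $a=\frac14\min\{1,\lambda/\Delta\}$. Also $\kappa(R)\le2/\Delta$.

Replace $\log$ by the polynomial of Lemma 2.2(1), and apply Algorithm 1. Since $k\sqrt a\ge1/2$, the bias at $\lambda$ is at most $4de^{-k\sqrt a}$. Its integral over $[0,\lambda_1]$, with the value at $\lambda_0$ used below $\lambda_0$, is
$$\lesssim d\lambda_0+d\int_0^\Delta e^{-\frac k2\sqrt{\lambda/\Delta}}\,d\lambda+d\lambda_1e^{-k/2}\lesssim\frac{d\Delta}{k^2}.$$
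By Theorem 3.4, the noise contributes at most $\lambda_1n^{1/10}\sqrt d$.

*The range $\lambda>\lambda_1$.* Let $M=\hat\Sigma+\lambda$, $R=M^{-1/2}$ and $Z=R(\Sigma-\hat\Sigma)R$. By (1) and (2), $\|Z\|\le\frac19\sqrt{\Delta/\lambda}$. Therefore
$$F(\lambda)=\log\det(M/\lambda)+\operatorname{tr}Z-\tfrac12\operatorname{tr}Z^2+O\big(d(\Delta/\lambda)^{3/2}\big).$$
The remainder integrates to $O(d\Delta/L^2)$.

Estimate $\operatorname{tr}Z^2$ by $\operatorname{tr}(\tilde Z_1\tilde Z_2)$. Here $\kappa(R)\le2/\lambda$, so Lemma 3.3 gives standard deviation $O(\sqrt d\,\Delta/\lambda)$. This integrates to $O(\sqrt d\,\Delta L)$.

The linear terms integrate to $\operatorname{tr}(J(\Sigma-\hat\Sigma))$, where
$$J=\log(\hat\Sigma+1)-\log(\hat\Sigma+\lambda_1),\qquad0\preceq J\preceq L.$$
We estimate $\operatorname{tr}(J\Sigma)$ by the mean of $x^*Jx$ over the main sample. The variance is at most $\operatorname{tr}(\Sigma J^2)/n$.

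We claim that $\operatorname{tr}(\Sigma J^2)\lesssim\log^2d$. If $n\le d^2$, this follows from $J\preceq L$. Otherwise, let $\hat\sigma_i$ be the eigenvalues of $\hat\Sigma$. By (2),
$$\operatorname{tr}(\Sigma J^2)\lesssim\sum_i\hat\sigma_i\log^2(2/\hat\sigma_i)+d\Delta L^2\lesssim\log^2d.$$
For the last step, the terms with $\hat\sigma_i\ge d^{-2}$ total $O(\log^2d)$, every other term is $O(1/d)$, and $d\Delta L^2\lesssim L^3/\sqrt n$.

*The total.* The error is
$$\lesssim\frac d{nL}+\frac{\log d}{\sqrt n}+\frac{\sqrt d\,L^5}{n^{9/10}}.$$
The last term is at most a constant times the geometric mean of $d/(nL)$ and $1/\sqrt n$. Since $L\gtrsim\log d$, the theorem follows. ∎

**Remark 4.2.** By the lower bound in Section 2, this is the minimax rate for all $n\gtrsim d/\log d$. In particular, the Vendi score of any $d$-dimensional embedding can be estimated within a factor $1+\epsilon$ from $O(d/(\epsilon\log d)+\log^2d/\epsilon^2)$ samples.

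## 5 An Estimator for the Rank

In this section the ambient dimension is arbitrary, and $d$ is a known upper bound on the rank of $\Sigma$. Let $\nu(\tau)$ be the number of eigenvalues of $\Sigma$ in $(0,\tau)$.

**Lemma 5.1.** *For every $\tau>0$, the rank of $\Sigma$ can be estimated with error*
$$\lesssim\nu(\tau)+d\exp\big(-c\min\{L,\sqrt{\tau nL}\}\big)+n^{1/10}\sqrt d,$$
*where $c>0$ is an absolute constant.*

*Proof.* Let $R=(\hat\Sigma+\Delta)^{-1/2}$, $B=R\Sigma R$ and $a=\frac14\min\{1,\tau/\Delta\}$. Let $q$ be the polynomial of Lemma 2.2(2). We apply Algorithm 1 to $\operatorname{tr}q(B)$.

All samples lie in the range of $\Sigma$ almost surely, and $q(0)=0$. The estimator is therefore unchanged if we restrict to that range, which has dimension at most $d$.

By (2), $\|B\|\le2$ and $\kappa(R)\le2/\Delta$. The eigenvalues of $B$ are those of
$$\Sigma^{1/2}(\hat\Sigma+\Delta)^{-1}\Sigma^{1/2}\succeq\tfrac1{1.1}\,\Sigma(\Sigma+\Delta)^{-1}.$$
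So at most $\nu(\tau)$ of them are below $a$, and the bias is at most $\nu(\tau)+2de^{-k\sqrt a}$. Now use $k\sqrt a\asymp\min\{L,\sqrt{\tau nL}\}$ and Theorem 3.4. ∎

**Theorem 5.2.** *Suppose that all nonzero eigenvalues of $\Sigma$ are at least $1/d$. For $d/\log d\le n\le d\log d$, the rank can be estimated with error $O\big(d\exp(-c\sqrt{n\log d/d})\big)$.*

*Proof.* Take $\tau=1/d$ in Lemma 5.1. In this range $\sqrt{nL/d}\lesssim L$ and $n^{1/10}\sqrt d\lesssim d^{0.7}$. The last term of the lemma is absorbed once $c$ is small enough. ∎

Estimating the number of components of a graph from a sample goes back to Frank [Fra78]. When vertices are sampled, a vanishing fraction does not suffice for general graphs [KW20]. When edges are sampled, it does.

**Corollary 5.3.** *Fix $\epsilon>0$. For every simple graph with known $|V|$ and $|E|$, the number of connected components can be estimated with error $\epsilon|V|$ from $O_\epsilon(|E|/\log|V|)$ independent uniformly random edges.*

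*Proof.* We may assume that $|V|$ is large in terms of $\epsilon$. If $|E|\le\epsilon|V|$, output $|V|$. Otherwise, map the edge $uv$ to $(e_u-e_v)/\sqrt2$. Then $\Sigma=\mathcal L/(2|E|)$ for the Laplacian $\mathcal L$, and the number of components is $K=|V|-\operatorname{rank}\Sigma$.

Fix an integer $s$. Take a spanning tree of each component. Split every such tree with at least $s$ edges into edge-disjoint subtrees with between $s$ and $3s$ edges. This gives at most $K+|V|/s$ pieces, which cover $V$ and have at most $4s$ vertices each.

If a real vector $f$ sums to zero on a piece, then on that piece $\sum_uf_u^2\le(4s)^2\sum_{uv}(f_u-f_v)^2$. By the min-max principle, $\mathcal L$ has at most $|V|/s$ nonzero eigenvalues below $1/(16s^2)$.

Apply Lemma 5.1 with $d=|V|$, $\tau=1/(32s^2|E|)$ and $n=\lceil C|E|/\log|V|\rceil$. The three terms total at most $\epsilon|V|$ if we first take $s$, and then $C$, large enough. ∎

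## 6 Results for the Spectrum and the Trace Distance

Let $\alpha_1\ge\dots\ge\alpha_d$ be the eigenvalues of $A=\Sigma_P-\Sigma_Q$.

**Theorem 6.1.** *There is an absolute constant $c>0$ such that, for all $n\ge d/\log d$, some estimator $\hat\alpha$ satisfies*
$$\Big(\mathbb E\|\hat\alpha-\alpha\|_1^2\Big)^{1/2}\lesssim\sqrt{\frac d{n\log n}}+n^{-c}$$
*for all distributions $P,Q$ on the unit ball of $\mathbb C^d$.*

The plan is to estimate the counting function $N(\theta)=\#\{i:\alpha_i>\theta\}$ for $\theta\in[-1,1]$. By Sylvester's law of inertia, $N(\theta)$ is the number of positive eigenvalues of any matrix $B$ congruent to $A-\theta$. We approximate this number by $\operatorname{tr}q_\ell(B)$. The approximation fails only on eigenvalues of $B$ near zero, and we show that few of these exist on average over $\theta$.

For $j\ge0$, put
$$\mu_j=2^j/d,\qquad t_j=(\mu_jnL)^{-1/2}=2^{-j/2}\sqrt{d/(nL)}.$$
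Partition $[-1,1]$ into $I_0=\{|\theta|\le\mu_0\}$ and the sets $I_j=\{\mu_{j-1}<|\theta|\le\mu_j\}$. We may assume that $t_0$ is below a small constant, since otherwise the zero vector satisfies the theorem. We ignore the finitely many $\theta$ for which $A-\theta$ is singular.

### 6.1 Counting Eigenvalues Near a Threshold

For $G\succ0$, let $D(\theta,G)$ be the number of eigenvalues of $G^{-1/2}(A-\theta)G^{-1/2}$ in $[-1,1]$. Equivalently, it is the number of nonnegative eigenvalues of $A-\theta+G$ minus the number of positive eigenvalues of $A-\theta-G$. Thus $D$ is nondecreasing in $G$.

**Lemma 6.2.** *For all $j\ge0$ and $u>0$,*
$$\int_{I_j}D\big(\theta,u(S+\mu_j)\big)\,d\theta\le44u+d\mu_j\mathbf 1[u>1/4].$$

*Proof.* Let $a_i^-\le a_i^+$ be the $i$th largest eigenvalues of $A-uS$ and $A+uS$. The integrand counts the intervals $[a_i^--u\mu_j,\ a_i^++u\mu_j]$ that contain $\theta$. We have $\sum_i(a_i^+-a_i^-)=2u\operatorname{tr}S\le4u$. So the integral is at most $4u$, plus $2u\mu_j$ for each interval that meets $I_j$.

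If $j=0$, there are at most $d=1/\mu_0$ intervals.

If $j\ge1$ and $u\le1/4$, an interval meeting $I_j$ has $a_i^+\ge\mu_j/4$ or $a_i^-\le-\mu_j/4$. Both $A\pm uS$ have trace norm at most $5/2$, so there are at most $20/\mu_j$ such intervals.

In the remaining case, use $D\le d$ and $|I_j|\le\mu_j$. ∎

### 6.2 Choosing the Congruence

Define
$$\ell_j=\Big\lfloor\frac k{100}\min\big\{1,\sqrt{\mu_j/\Delta}\big\}\Big\rfloor.$$
Our assumptions on $t_0$ and $n$ give $\ell_j\ge4$.

**Lemma 6.3.** *For $\theta\in I_j$ there is a matrix $B$ congruent to $A-\theta$ with the following properties.*

1. *$\|B\|\le1$, and $\operatorname{tr}q_{\ell_j}(B)$ is a preconditioned polynomial.*
2. *For $0<s\le1/4$, at most $D\big(\theta,\ Cs\ell_jt_j(S+\mu_j)\big)$ eigenvalues of $B$ lie in $[-s,s]$, where $C$ is an absolute constant.*

*Proof.* Write $\mu=\mu_j$ and $\ell=\ell_j$.

*Case 1: $\mu\le\Delta$.* The pilot cannot resolve this scale, so we spend part of the degree on an approximate inverse square root of $S+\mu$. Here $\ell t_j\asymp1$. Let
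$$R=(\hat S+\Delta)^{-1/2},\qquad U=R(S+\mu)R,\qquad V=R(A-\theta)R.$$
By (2), $\kappa(R)\le2/\Delta$ and $U$ has its spectrum in $[a,2]$, where $a=\mu/(4\Delta)$. Since $\pm A\preceq S$ and $|\theta|\le\mu$, we have $\pm V\preceq U$. Take $p$ from Lemma 2.2(3), and set
$$B=p(U)\,V\,p(U).$$
Then $\pm B\preceq p(U)Up(U)\preceq I$.

The polynomial $p$ has degree at most $4\sqrt{\Delta/\mu}$. So $q_\ell(B)$ is a noncommutative polynomial in $U$ and $V$ of degree at most $11\ell\cdot9\sqrt{\Delta/\mu}\le k$. The sum of absolute coefficients is submultiplicative. By Lemma 2.2 it is at most $\exp(O(\ell\sqrt{\Delta/\mu}))\le C_1^k$. This proves property 1.

We have $B=X^*(A-\theta)X$ for the invertible matrix $X=Rp(U)$. Hence $B$ is unitarily equivalent to $\Gamma^{-1/2}(A-\theta)\Gamma^{-1/2}$, where
$$\Gamma=(XX^*)^{-1}=R^{-1}p(U)^{-2}R^{-1}\preceq4(S+\mu).$$
The number of eigenvalues of $B$ in $[-s,s]$ is therefore $D(\theta,s\Gamma)\le D(\theta,4s(S+\mu))$.

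*Case 2: $\mu>\Delta$.* Now the pilot locates $A$ well, and we magnify the directions in which it is close to $\theta$. Here $\ell t_j\asymp\sqrt{\Delta/\mu}$. Let
$$G=\sqrt{\Delta/\mu}\,(\hat S+\mu),\qquad K=G^{-1/2}(A-\theta)G^{-1/2},\qquad\hat K=G^{-1/2}(\hat A-\theta)G^{-1/2}.$$
By (1) and (2), $\|K-\hat K\|\le1/4$. Define
$$W=\max\{|\hat K|,1\}^{-1/2},\qquad B'=WKW,\qquad B=B'/2,$$
where the maximum is taken eigenvalue by eigenvalue. The matrix $W\hat KW$ is $\hat K$ with its eigenvalues clipped to $[-1,1]$, and $B'$ is within $1/4$ of it. So $\|B\|\le1$.

Moreover, $B=R^*(A-\theta)R$ for $R=G^{-1/2}W/\sqrt2$. We have $\|R\|^2\le(\Delta\mu)^{-1/2}$ and, by (2), $\|R^*SR\|\le\sqrt{\mu/\Delta}$. Thus $\kappa(R)\le1/\Delta$, and property 1 follows.

For property 2, split the space in two. Block $1$ is the spectral subspace of $\hat K$ for $[-1,1]$, and block $2$ is its orthogonal complement. On block $2$, the matrix $W\hat KW$ has eigenvalues $\pm1$. Hence $\|(B'_{22})^{-1}\|\le4/3$ and $\|B'_{21}\|\le1/4$. Block inversion gives
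$$B'^{-1}=\begin{pmatrix}0&0\\0&(B'_{22})^{-1}\end{pmatrix}+Y\,(B'^{-1})_{11}\,Y^*,\qquad Y=\begin{pmatrix}I\\-(B'_{22})^{-1}B'_{21}\end{pmatrix},$$
with $\|Y\|^2\le10/9$. Since $W$ is the identity on block $1$, we have $(B'^{-1})_{11}=(K^{-1})_{11}$. The singular values, in decreasing order, therefore satisfy
$$\sigma_i(B'^{-1})\le\tfrac43+\tfrac{10}9\,\sigma_i(K^{-1}).$$
If $\sigma_i(B'^{-1})\ge1/(2s)\ge2$, this forces $\sigma_i(K^{-1})\ge1/(8s)$. So the number of eigenvalues of $B$ in $[-s,s]$ is at most
$$D(\theta,8sG)\le D\big(\theta,\ 9s\sqrt{\Delta/\mu}\,(S+\mu)\big).\qquad∎$$

### 6.3 Error Analysis

*Proof of Theorem 6.1.* Fix a constant $\eta\in(0,1/10]$ such that $\exp(-\lfloor k/100\rfloor/64)\lesssim n^{-2\eta}$. Put $\theta_*=n^{\eta-1}$. For $\theta\in I_j$ we define $\hat N(\theta)$ as follows.

* If $\mu_j\le\theta_*$, it is the output of Algorithm 1 on $\operatorname{tr}q_{\ell_j}(B)$, with $B$ from Lemma 6.3.
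* If $\mu_j>\theta_*$, it is the number of eigenvalues of $\hat A$ above $\theta$.

We output a sorted $\hat\alpha\in[-1,1]^d$ whose counting function is closest to $\hat N$ in $L^1[-1,1]$. The $\ell_1$ distance between two sorted vectors equals the $L^1$ distance between their counting functions. Hence
$$\|\hat\alpha-\alpha\|_1\le2\int_{-1}^1|\hat N-N|\,d\theta.$$

*Large thresholds.* If $\mu_j>\theta_*$, then (1) gives
$$|\hat N(\theta)-N(\theta)|\le D\big(\theta,\tfrac1{10}\sqrt{\Delta/\mu_j}\,(S+\mu_j)\big).$$
By Lemma 6.2, these $j$ contribute $O(\sqrt{\Delta/\theta_*})=O(\sqrt L\,n^{-\eta/2})$ in total.

*Noise.* The remaining thresholds have total length at most $2\theta_*$, and $d\lesssim nL$. By Theorem 3.4, their noise contributes $O(\theta_*n^{1/10}\sqrt d)=O(\sqrt L\,n^{-3/10})$.

*Bias.* Let $\mu_j\le\theta_*$ and $\ell=\ell_j$. Consider an eigenvalue $b$ of $B$ with $|b|\le1/8$, and let $r\ge0$ be least with $|b|\le2^r/\ell$. Then $2^r/\ell\le1/4$, and by Lemma 2.2(4) this eigenvalue contributes $O(8^{-r})$ to the bias. Every other eigenvalue contributes $O(\ell^{-3}e^{-\ell/64})$. Lemma 6.3(2) now gives
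$$|\operatorname{tr}q_\ell(B)-N(\theta)|\lesssim\sum_{r\ge0}8^{-r}D\big(\theta,C2^rt_j(S+\mu_j)\big)+d\,\ell^{-3}e^{-\ell/64}.$$
By Lemma 6.2, the integral of the sum over $I_j$ is
$$\lesssim\sum_{r\ge0}8^{-r}\Big(2^rt_j+d\mu_j\mathbf 1[C2^rt_j>1/4]\Big)\lesssim t_j+d\mu_jt_j^3=t_j(1+t_0^2)\lesssim t_j.$$

It remains to integrate the last term of the bias. If $\mu_j\le\Delta$, it is $O(dt_j^3)$, and its integral over $I_j$ is again $O(t_j)$. If $\mu_j>\Delta$, it is $O(dn^{-2\eta})$, and all such $j$ together contribute $O(d\theta_*n^{-2\eta})=O(Ln^{-\eta})$.

Finally, $\sum_jt_j\lesssim t_0=\sqrt{d/(nL)}$. Adding the contributions proves the theorem with $c=\eta/3$. ∎

**Corollary 6.4.** *There is an absolute constant $c>0$ such that, for $d^{-c}\le\epsilon\le c$, $\Theta(d/(\epsilon^2\log d))$ samples are necessary and sufficient for each of the following, with error $\epsilon$: estimating the trace norm of $\Sigma_P-\Sigma_Q$, and estimating the sorted spectrum of $\Sigma_P$ in $\ell_1$.*

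*Proof.* For the trace norm, output $\|\hat\alpha\|_1$. For the spectrum, take $Q$ to be the point mass at $0$. In this range of $\epsilon$, the term $n^{-c}$ of Theorem 6.1 is dominated by the first term. The lower bounds are in Section 2. ∎

**Remark 6.5.** For the edge vectors of Corollary 5.3 and $\epsilon$ as above, this recovers the Laplacian spectrum of any graph with $\ell_1$ error $\epsilon|E|$ from $O(|V|/(\epsilon^2\log|V|))$ random edges, given $|E|$. For constant $\epsilon$, most vertices are incident to no sampled edge.

## 7 Towards Optimal Rates at Every Accuracy

Our bound for the entropy is optimal for every $n\gtrsim d/\log d$. Theorem 6.1 falls short of this: it matches the lower bound only for $n\le d^{1+c}$, with a small constant $c$. For discrete distributions, the rate $\sqrt{d/(n\log n)}$ for the sorted vector persists until $n$ is about $d^3$ [HJW18]. The loss in our proof comes from charging all $d$ eigenvalues at every threshold, in both the variance and the tail of $q_\ell$. We leave open whether the matrix and diagonal problems have the same rate in this whole range.

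## References

* [Bac23] F. Bach. Information theory with kernel methods. *IEEE Trans. Inf. Theory*, 2023.
* [BST26] A. Bakshi, A. V. Singh, X. Tan. Optimal spectrum estimation. arXiv:2609.30171.
* [CGW26a] Z. Chen, M. Gao, Q. Wang. Optimal von Neumann entropy estimation. arXiv:2608.11151.
* [CGW26b] Z. Chen, M. Gao, Q. Wang. Optimal trace distance estimation. arXiv:2611.32530.
* [CL11] T. Cai, M. Low. Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. *Ann. Statist.*, 2011.
* [CLM+15] M. Cohen, Y. T. Lee, C. Musco, C. Musco, R. Peng, A. Sidford. Uniform sampling for matrix approximation. *ITCS*, 2015.
* [FD23] D. Friedman, A. B. Dieng. The Vendi score: a diversity evaluation metric for machine learning. *TMLR*, 2023.
* [FOW26] M. Fanizza, R. O'Donnell, C. Wadhwa. Spectrum estimation is almost as hard as tomography. arXiv:2607.29680.
* [Fra78] O. Frank. Estimation of the number of connected components in a graph by using a sampled subgraph. *Scand. J. Statist.*, 1978.
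* [HJW18] Y. Han, J. Jiao, T. Weissman. Local moment matching. *COLT*, 2018.
* [HMS15] I. Han, D. Malioutov, J. Shin. Large-scale log-determinant computation through stochastic Chebyshev expansions. *ICML*, 2015.
* [JHW18] J. Jiao, Y. Han, T. Weissman. Minimax estimation of the $L_1$ distance. *IEEE Trans. Inf. Theory*, 2018.
* [JVHW15] J. Jiao, K. Venkat, Y. Han, T. Weissman. Minimax estimation of functionals of discrete distributions. *IEEE Trans. Inf. Theory*, 2015.
* [KL23] V. Koltchinskii, M. Li. Functional estimation in high-dimensional and infinite-dimensional models. Preprint, 2023.
* [KV17] W. Kong, G. Valiant. Spectrum estimation from samples. *Ann. Statist.*, 2017.
* [KW20] J. Klusowski, Y. Wu. Estimating the number of connected components in a graph via subgraph sampling. *Bernoulli*, 2020.
* [LNS99] O. Lepski, A. Nemirovski, V. Spokoiny. On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields*, 1999.
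* [LNW14] Y. Li, H. Nguyen, D. Woodruff. On sketching matrix norms and the top singular vector. *SODA*, 2014.
* [OF25] A. Ospanov, F. Farnia. Do Vendi scores converge with finite samples? *UAI*, 2025.
* [Pan03] L. Paninski. Estimation of entropy and mutual information. *Neural Computation*, 2003.
* [PSTW26] A. Pelecanos, J. Spilecki, E. Tang, J. Wright. The Keyl–Werner algorithm is not optimal for spectrum estimation. arXiv:2607.27117.
* [Tro15] J. Tropp. An introduction to matrix concentration inequalities. *Found. Trends Mach. Learn.*, 2015.
* [VV11] G. Valiant, P. Valiant. Estimating the unseen. *STOC*, 2011; and The power of linear estimators. *FOCS*, 2011.
* [VY17] E. Vecharynski, C. Yang. Preconditioned iterative methods for eigenvalue counts. 2017.
* [WPH+22] J. Wenger, G. Pleiss, P. Hennig, J. Cunningham, J. Gardner. Preconditioning for scalable Gaussian process hyperparameter optimization. *ICML*, 2022.
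* [WY16] Y. Wu, P. Yang. Minimax rates of entropy estimation on large alphabets via best polynomial approximation. *IEEE Trans. Inf. Theory*, 2016.
* [WY19] Y. Wu, P. Yang. Chebyshev polynomials, moment matching, and optimal estimation of the unseen. *Ann. Statist.*, 2019.

## A The Approximating Polynomials

*Proof of Lemma 2.2.* Let $T_j$ be the Chebyshev polynomials, and put
$$z(b)=\frac{2+a-2b}{2-a},\qquad\varrho=\frac{\sqrt2-\sqrt a}{\sqrt2+\sqrt a}\le1-\sqrt a,\qquad c_a=\frac{(\sqrt2+\sqrt a)^2}4.$$
The map $z$ sends $[a,2]$ onto $[-1,1]$, and $b=c_a(1-2\varrho z(b)+\varrho^2)$. In particular $z(0)=(\varrho+\varrho^{-1})/2$, so
$$T_j(z(0))\ge\tfrac12\varrho^{-j}\ge\tfrac12e^{j\sqrt a}.$$

(1) On $[a,2]$ we have $\log b=\log c_a-2\sum_{j\ge1}\varrho^jT_j(z(b))/j$. Truncating after $j=k$ leaves an error of at most $2\varrho^k/(k(1-\varrho))$.

(2) Take $1-T_k(z(b))/T_k(z(0))$, and use that $T_k$ is increasing on $[1,\infty)$.

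(3) Let $j=\lceil2/\sqrt a\rceil$. For each $s\ge0$,
$$p_s(b)=\frac{1-T_j(z(b))/T_j(z(-s^2))}{b+s^2}$$
is a polynomial of degree $j-1$. On $[a,2]$ it approximates $1/(b+s^2)$ with relative error at most $2e^{-2}<1/3$. Since $b^{-1/2}=\frac2\pi\int_0^\infty\frac{ds}{b+s^2}$, we can take $p=\frac34\cdot\frac2\pi\int_0^\infty p_s\,ds$.

(4) Consider the even, nonnegative polynomial $w(b)=(T_{2\ell+1}(b)/b)^4(1-b^2)^\ell$ on $[-1,1]$. It has degree $10\ell$, and $w(b)\le b^{-4}e^{-\ell b^2}$. Because $|T_{2\ell+1}(b)|=|\sin((2\ell+1)\arcsin b)|$, we have $w(b)\gtrsim\ell^4$ for $|b|\le1/(3\ell)$. Hence $\int_{-1}^1w\gtrsim\ell^3$. Set
$$q_\ell(b)=\int_{-1}^bw\Big/\int_{-1}^1w.$$
Its distance from $\mathbf 1[b>0]$ is at most $1$, and is also $\lesssim(\ell|b|)^{-3}e^{-\ell b^2}$. Together these give the stated bound.

For the last claim, expand the polynomial in the Chebyshev basis of the interval. Each coefficient in that expansion is $O(1)$. The absolute coefficients of $T_i(b)$ sum to at most $3^i$, and those of $T_i(2b-3)$ sum to at most $15^i$. ∎
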